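\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\FF}{{\rm FF}}
\newcommand{\RH}{{\rm RH}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
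\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Equivariant local systems on Drinfeld's upper half space]{The pro-\'etale cohomology of equivariant local systems on Drinfeld's upper half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the geometric pro-\'etale cohomology of Drinfeld's upper half space, in any dimension and over any $p$-adic field, with coefficients in an arbitrary equivariant $\Qp$-local system. For isotrivial coefficients, among them all automorphic ones, the answer is given by generalized Steinberg representations, Orlik--Strauch representations and a chain of vector bundles on the Fargues--Fontaine curve. In general the same formula holds on a finite layer of the Drinfeld tower.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a finite extension $K$ of $\Qp$ and an integer $d\geq 1$, and put $n=d+1$. Deleting the $K$-rational hyperplanes from $\bbP^d_K$ leaves Drinfeld's upper half space $\cX$, a Stein space on which $G={\rm GL}_n(K)$ acts. Colmez, Dospinescu and Nizio{\l} \cite{CDN} proved that there are $G\times\Gamma_K$-equivariant extensions
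\begin{equation}\label{CDN}
0\to (\Omega^{s-1}(\cX)/\ker d)\hot_K\Cp(-s)\to H^s(\cX_\Cp,\Qp)\to v_s'(-s)\to 0,
\end{equation}
where $v_s=v^G_{P_{(d-s+1,1,\ldots,1)}}(\Qp)$ is a smooth generalized Steinberg representation. Orlik \cite{O3} gave a second proof. He also filtered the left hand term so that the graded pieces are dual to representations $\cF^G_{P_{(j+1,d-j)}}(M,St_{d-j})$ in the sense of \cite{OS}. A third proof is due to Bosco \cite{Bo1}, and the finer structure of the differential forms on $\cX$ is studied by Breuil and Qian \cite{BQ}. Non-constant coefficients were treated in dimension one by Vanhaecke \cite{V}. He computes the cohomology of ``isotrivial opers'' on curves and applies this to the symmetric powers of the universal local system on the Drinfeld tower for ${\rm GL}_2(\Qp)$. We know of no such computation for $d\geq 2$.

Here we extend both parts of Orlik's theorem to equivariant coefficients, for all $d$ and $K$. Let $K\subset L\subset\Cp$ be a complete discretely valued field, and let $\bbV$ be a $G$-equivariant $\Qp$-local system on $\cX_L$. We do not assume that $\bbV$ is de Rham, that it has a lattice, or that it comes from a group representation. Widening slightly the terminology of \cite{V}, we call $\bbV$ \emph{isotrivial} on a covering $Y$ of $\cX$ if $\bbV\otimes\bbB_e$ is a free $\bbB_e$-module on $Y_\Cp$.

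A vector bundle $\cE$ on the Fargues--Fontaine curve $\FF$ is a pair $(N,\Lambda)$, where $N$ is a finite free $B_e$-module and $\Lambda$ is a $B^+_\dR$-lattice in $W=N\otimes B_\dR$. We write $H^{s,0}(Y,\cE)$ and $H^{s,1}(Y,\cE)$ for the kernel and the cokernel of the natural map (cf.\ Lemma \ref{BdR})
\begin{equation}\label{beta}
N\otimes_{B_e}H^s(Y_\Cp,\bbB_e)\longrightarrow \Hom\big(H^s_\dR(Y)',\,W/t^{-s}\Lambda\big).
\end{equation}
These groups involve only the cohomology of $Y$ with constant period coefficients. We prove:

\medskip
{\it \noindent{\bf Theorem:} Let $\bbV$ be any $G$-equivariant $\Qp$-local system of rank $r$ on $\cX_L$.

i) $\bbV$ is isotrivial on a geometric component $Y$ of a finite layer of the Drinfeld tower. Let $\Delta$ be the Galois group of $Y_\Cp\to\cX_\Cp$. There are equivariant vector bundles $\cE_0\subset\cE_1\subset\cdots\subset\cE_d$ of rank $r$ on $\FF$ such that, for $0\leq s\leq d$, the $G\times\Gamma_L$-module $H^s(\cX_\Cp,\bbV)$ has a filtration with graded pieces (from sub to quotient)
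$$H^{s-1,1}(Y,\cE_{s-1})^\Delta,\qquad T^s(Y)^\Delta,\qquad H^{s,0}(Y,\cE_s)^\Delta .$$
For $s>d$ the cohomology vanishes.

ii) $T^s(Y)$ is a finite successive extension of modules $F\hot Q$, where $Q$ is a $B_\dR^+$-module of finite length and $F$ is one of the following: the sections $E_\mu(Y)$ of an irreducible homogeneous bundle of singular weight, the coboundaries $B^k_\lambda(Y)$ in a dual BGG complex, or $H^k_\dR(Y)\otimes S_\lambda$ for an irreducible algebraic representation $S_\lambda$ of $G$.

iii) If $\bbV$ is isotrivial on $\cX$, one may take $Y=\cX_L$, and the three pieces are
$$\Hom_\Qp\big(v_{s-1},H^1(\FF,\cE_{s-1})\big)(1-s),\quad T^s(\cX),\quad \Hom_\Qp\big(v_s,H^0(\FF,\cE_s)\big)(-s).$$
Each $F$ is then either $v_k'\otimes S_\lambda$ or has a filtration $F=Z^0\supset\cdots\supset Z^d=0$ by closed subspaces with
$$(Z^j/Z^{j+1})'\cong\cF^G_{P_{(j+1,d-j)}}(M_j,St_{d-j}),$$
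where $M_j$ is the module of local cohomology classes in Proposition \ref{OS}.}

\medskip
The bundles $\cE_s$ and the modules $Q$ are explicit. They are read off from the Koszul complex of a single lattice attached to $\bbV$, see (\ref{Lambda_s}) and Proposition \ref{main_dR}.

The basic examples are the automorphic local systems $\bbV_\lambda$ on $\cX_{\breve K}$, which come from the algebraic representations of the Galois group $D^\times$ of the tower. They have coefficients in a large finite extension $E$ of $\Qp$ and are indexed by tuples of integers $\lambda^\sigma=(\lambda^\sigma_0\leq\cdots\leq\lambda^\sigma_d)$, one for each embedding $\sigma:K\to E$. Put $|\lambda^\sigma|=\sum_i\lambda_i^\sigma$ and $W_\lambda=\bigotimes_\sigma(S_{\lambda^\sigma}\otimes_{K,\sigma}E)$. Let $W^\sigma$ be the same tensor product without the factor $\sigma$.

\medskip
{\it\noindent{\bf Corollary:} There are line bundles $\cL_0,\ldots,\cL_d$ on $\FF\otimes_\Qp E$ with
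$$\deg\cL_s=[E:K]\sum\nolimits_\sigma\big(\lambda^\sigma_s-|\lambda^\sigma|/n\big)$$
such that $H^s(\cX_\Cp,\bbV_\lambda)$, $0\leq s\leq d$, has a $G\times\Gamma_{\breve K}$-stable filtration with graded pieces
\begin{gather*}
\Hom_\Qp\big(v_{s-1},W_\lambda\otimes_EH^1(\cL_{s-1})\big)(1-s),\\
\bigoplus\nolimits_\sigma B^s_{\lambda^\sigma}(\cX)\hot_K\big(t^{-\lambda^\sigma_s-s}B^+_\dR/t^{-\lambda^\sigma_{s-1}-s+1}B^+_\dR\big)\otimes_{K,\sigma}W^\sigma,\\
\Hom_\Qp\big(v_s,W_\lambda\otimes_EH^0(\cL_s)\big)(-s).
\end{gather*}
The first two pieces are absent for $s=0$.}

\medskip
For $\lambda=0$ this is (\ref{CDN}). For other weights the position of $v_s$ depends on a sign. If $\deg\cL_s\geq0$, it gives a quotient of $H^s$, with finite multiplicity exactly when $\deg\cL_s=0$. If $\deg\cL_s<0$, it gives a submodule of $H^{s+1}$ instead.

As in \cite{O3}, we describe the cohomology as a module and do not discuss its topology. For a non-trivial covering $Y$ we do not compute $H^s(Y_\Cp,\bbB_e)$ and $H^s_\dR(Y)$. Some such input is unavoidable in i), since the direct image of $\Qp$ from any layer of the tower is an equivariant local system.

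The reduction to period sheaves follows Le Bras \cite{LB}, Bosco \cite{Bo1} and Vanhaecke \cite{V}. The main point is then the $\bbB_\dR^+$-cohomology. In Section 1 we show that it is computed by a homogeneous lattice in a trivial connection. For this we move $\bbV$ to the Lubin--Tate side, as Kohlhaase \cite{Koh} does for vector bundles. In Section 2 we decompose the de Rham complex of such a lattice by means of the center of the enveloping algebra. This is a version over $B_\dR^+$ of the construction of dual BGG complexes, cf.\ \cite{Fa,S,CS}. The theorem is proved in Section 3. The last section contains the proof of the corollary and a family of equivariant local systems which are not automorphic.

\vspace{0.5cm}
{\it Notation:} We write $\pi$ for a uniformizer of $K$, $\Gamma_L$ for the absolute Galois group of $L$, and $\breve L$ for its completed maximal unramified extension. We put $R=B_\dR^+$, with its usual uniformizer $t$. For $\cE=(N,\Lambda)$ one has $H^0(\FF,\cE)=N\cap\Lambda$ and $H^1(\FF,\cE)=W/(N+\Lambda)$. A prime on a topological vector space denotes the strong dual. Local systems are pro-\'etale of finite rank. Equivariance under a $p$-adic group always means equivariance under the associated sheaf of groups.

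As in \cite{O3}, $\bbP^d_K$ is the space of lines in $U=K^n=\bigoplus_{i=0}^dKe_i$, where $g\in G$ acts by $q\mapsto qg^{-1}$, and $P_{(i_1,\ldots,i_k)}$ is a lower standard parabolic subgroup. We identify ${\bf G}={\rm GL}_n$ with ${\rm GL}(U)$ and write $\frg$ for its Lie algebra. Let ${\bf P}$ be the stabilizer of $Ke_0$, with Levi factor ${\bf M}={\rm GL}(Ke_0)\times{\rm GL}(U_1)$, where $U_1=\bigoplus_{i\geq1}Ke_i$. The abelian subalgebra $\frn=\Hom(Ke_0,U_1)$ of $\frg$ has the basis $x_i:e_0\mapsto e_i$. On $\mathbb A^d\supset\cX$ we use the coordinates $z_i=q_i/q_0$, and we put $u(z)=\exp(\sum z_ix_i)$.

\section{Some preparations}

We use two general results. Let $Z$ be a smooth rigid variety over $L$ and $\bbV$ a local system of rank $r$ on $Z$. Put $\cO^+=\cO_Z\hot_LR$, and let $\nu$ be the projection from the pro-\'etale site of $Z_\Cp$ to the analytic site of $Z$.

\smallskip
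(A) {\it Riemann--Hilbert correspondence} (\cite[Thm.\ 3.8]{LZ}, \cite[\S3.2]{DLLZ}). The complex $\RH^+(\bbV)=R\nu_*(\bbV\otimes{\rm Fil}^0\cO\bbB_\dR)$ is a locally free $\cO^+$-module of rank $r$ in degree $0$, and its formation commutes with pull-back. The module $\RH(\bbV)=\RH^+(\bbV)[1/t]$ has an integrable connection $\nabla$ such that $t\nabla$ preserves $\RH^+(\bbV)$. There is a horizontal isomorphism $\RH(\bbV)\otimes\cO\bbB_\dR\cong\bbV\otimes\cO\bbB_\dR$. By the Poincar\'e lemma,
\begin{equation}\label{poincare}
R\nu_*(\bbV\otimes\bbB^+_\dR)=\big(t^{-i}\RH^+(\bbV)\otimes\Omega^i_Z,\nabla\big)_{i\geq0}.
\end{equation}

(B) {\it Finiteness} (\cite{ALBM}, \cite[\S\S1.2, 1.3]{LNRZ}). If $Z$ is proper, the complexes $R\Gamma(Z_\Cp,\bbV\otimes\bbB_I)$, for compact intervals $I\subset(0,\infty)$ with rational endpoints, are perfect over the rings $B_I$ and glue to a perfect complex on $\FF$.

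\smallskip
Suppose that $Z_\Cp$ is connected. Then $H^0(Z_\Cp,\bbB_\dR)=B_\dR$, and evaluation at a point gives $H^0(Z_\Cp,\bbB_e)=B_e$. So $\bbV$ is isotrivial if and only if $N=H^0(Z_\Cp,\bbV\otimes\bbB_e)$ is free and $N\otimes_{B_e}\bbB_e=\bbV\otimes\bbB_e$. Since $B_e$ is a principal ideal domain, direct summands of finite free $\bbB_e$-modules are free.

\begin{Lemma}\label{proj}
Every local system $\bbV$ on $\bbP^d_L$ is isotrivial.
\end{Lemma}

\begin{proof}
By GAGA over $R$ \cite[\S4.1]{DLLZ}, $\RH(\bbV)$ comes from an algebraic vector bundle with integrable connection on projective space over the field $B_\dR$. Such a connection is trivial, by the Lefschetz principle and since $\bbP^d(\mathbb C)$ is simply connected. Taking horizontal sections in (A) gives $\bbV\otimes\bbB_\dR=W\otimes\bbB_\dR$ for an $r$-dimensional $B_\dR$-vector space $W$.

Let $\mathcal H$ be the zeroth cohomology sheaf of the complex in (B). By perfectness, the completion of that complex at $\infty$ is $R\Gamma(\bbP^d_\Cp,\bbV\otimes\bbB_\dR^+)$. Thus $\mathcal H$ has rank $r$. Its sections over $\FF\setminus\{\infty\}$ lie in $N=H^0(\bbP^d_\Cp,\bbV\otimes\bbB_e)$, so $N$ has rank at least $r$.

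Fix $y\in\bbP^d(L)$. The map $N\to\bbV_y\otimes B_e$ is injective because $N\subset W=\bbV_y\otimes B_\dR$. Its cokernel is therefore a finitely generated torsion module, supported on a finite $\Gamma_L$-stable subset of $\FF\setminus\{\infty\}$. But $\infty$ is the only closed point with finite orbit \cite[Prop.\ 10.1.1]{FF}. Hence $N=\bbV_y\otimes B_e$. The same holds for the module $N^\vee$ attached to $\bbV^\vee$, so the pairing $N\times N^\vee\to H^0(\bbP^d_\Cp,\bbB_e)=B_e$ is perfect. Thus the composite
$$N\otimes\bbB_e\to\bbV\otimes\bbB_e\to\Hom_{B_e}(N^\vee,\bbB_e)$$
is an isomorphism. All three modules are locally free of rank $r$, so both maps are isomorphisms.
\end{proof}

\begin{Lemma}\label{algebraic}
Let ${\bf H}$ be a simply connected semisimple group over $\Qp$. Suppose that $H={\bf H}(\Qp)$ acts on a geometrically connected $Z$, and that $\bbV$ is $H$-equivariant and isotrivial. Then there are a finite-dimensional semisimple $\Qp$-subalgebra $A\subset\End_{B_e}(N)$ and an algebraic homomorphism ${\bf H}\to A^\times$ which agrees with the action of $H$ on an open normal subgroup.
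\end{Lemma}

\begin{proof}
Let $\tau$ be the action of $H$ on $W=N\otimes B_\dR$, and let $H_0$ be a compact open subgroup. Restrict the equivariant structure to $H_0\times\{y\}$ for some $y\in Z(\Cp)$. This shows that the matrix coefficients of $\tau|_{H_0}$ lie in $\bbB_\dR(H_0\times{\rm Spa}\,\Cp)=C^0(H_0,R)[1/t]$. So $H_0$ stabilizes a lattice $\Lambda^0$, and the homomorphisms $H_0\to{\rm GL}(\Lambda^0/t^k)$ are continuous. Their targets are Banach Lie groups over $\Qp$, so they are analytic \cite[III, \S8, Thm.\ 1]{Bou}.

The differentials give a homomorphism ${\rm Lie}\,H\to\End_R(\Lambda^0)$. A finite-dimensional representation of ${\rm Lie}\,H$ over the field $B_\dR$ is a sum of irreducible ones defined over $\overline{\mathbb Q}_p$. Hence the image $A$ of the enveloping algebra is finite-dimensional and semisimple, and the homomorphism integrates to $\tau^{\rm alg}:{\bf H}\to A^\times$.

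The operators $\tau^\infty(h)=\tau(h)\tau^{\rm alg}(h)^{-1}$ commute with $A$, so $\tau^\infty$ is a representation of $H$. On $H_0$ it has finite image and open kernel modulo each $t^k$. The kernel of ${\rm GL}(\Lambda^0/t^k)\to{\rm GL}(\Lambda^0/t)$ is torsion free. Therefore $\tau^\infty$ is trivial on its kernel modulo $t$, and $\ker\tau^\infty$ is open. This subgroup is Zariski dense, so its image spans $A$. In particular $A$ preserves $N$.
\end{proof}

We recall the two towers, cf.\ \cite[\S7.2]{SW1}, \cite[Lectures 23, 24]{SW2}. A point of $\cX$ with values in a perfectoid space is a line $\ell$ in $U\otimes\cO$. It defines a modification $U\otimes_K\cO\subset\cU$ on the relative Fargues--Fontaine curve of $K$, whose lattice at $\infty$ is $U\otimes_K\bbB^+_\dR+t^{-1}\ell$. At a geometric point, such a modification is isomorphic to $\cO(1/n)$ exactly when $\ell$ lies in no rational hyperplane. Let $D$ be the division algebra of geometric endomorphisms of $\cO(1/n)$, and put $\cM={\rm Isom}(\cO(1/n),\cU)$. The group $G\times D^\times$ acts on $\cM_{\breve K}$. This space is a $D^\times$-torsor over $\cX_{\breve K}$ and, through the Gross--Hopkins period map, a $G$-torsor over $\bbP^d_{\breve K}$. The layers
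$$\Sigma_m=\cM/\pi^{\mathbb Z}(1+\pi^mO_D),\qquad m\geq1,$$
are $G$-equivariant finite \'etale coverings of $\cX$. Over the unramified extension of degree $n$ they are Galois with group $\Delta_m=D^\times/\pi^{\mathbb Z}(1+\pi^mO_D)$.

The local system $\bbV_D=\Hom(\cO(1/n),\cU)$ on $\cX_{\breve K}$ belongs to the regular representation $D$ of $D^\times$. It is isotrivial, because
\begin{equation}\label{VD}
\bbV_D\otimes_K\cO=\cU\otimes\cO(-1/n)
\end{equation}
agrees with the constant bundle $U\otimes\cO(-1/n)$ away from $\infty$.

From now on $\bbV$ is a $G$-equivariant local system of rank $r$ on $\cX_L$.

\begin{Proposition}\label{potential}
For large $m$, $\bbV$ is isotrivial on every connected component of $\Sigma_{m,\Cp}$.
\end{Proposition}

\begin{proof}
Let $D^1\subset D^\times$ be the kernel of the reduced norm, viewed as a simply connected group over $\Qp$. The bundle $\det\cU=\det U\otimes\cO(\infty)$ is constant. Fixing an isomorphism of it with $\det\cO(1/n)$ reduces $\cM_\Cp$ to a $D^1$-torsor $\cM^1$ over $\cX_\Cp$. Each algebraic representation $A$ of $D^1$ is a direct summand of a sum of tensor products of $D$ and its dual. So the local system $\bbV_A$ attached to $A$ and $\cM^1$ is isotrivial.

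The pull-back of $\bbV$ to $\cM_{\breve L}$ descends to a $D^\times$-equivariant local system on $\bbP^d_{\breve L}$. By Lemma \ref{proj} we obtain a $D^1$-equivariant isomorphism $\bbV\otimes\bbB_e\cong N_1\otimes\bbB_e$ on $\cM^1$, where $N_1$ is free over $B_e$. By Lemma \ref{algebraic}, for large $m$ the group $D^1_m=D^1\cap(1+\pi^mO_D)$ acts on $N_1$ through an algebraic homomorphism $D^1\to A^\times$.

Since $A$ is separable, the map $A\otimes_\Qp N_1\to N_1$ has an $A\otimes B_e$-linear section, where $A$ acts on the source through the first factor. Hence on $\cM^1/D^1_m$ the module $\bbV\otimes\bbB_e$ is a direct summand of the free module $(\bbV_A\otimes\bbB_e)^r$. It is therefore free on each component. Finally, $\cM^1/D^1_m$ is open and closed in $\Sigma_{m,\Cp}$, and $\Delta_m$ permutes the components of $\Sigma_{m,\Cp}$ transitively.
\end{proof}

Fix such an $m$. Choose a finite Galois extension $L'/L$ over which the action of $\Delta_m$ and all geometric components of $\Sigma_m$ are defined, and over which these components have rational points. Let $Y\subset\Sigma_{m,L'}$ be one of them. The stabilizer $\tilde G$ of $Y_\Cp$ in $G\times(\Delta_m\rtimes\Gamma_L)$ is an extension
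$$1\to\Delta\to\tilde G\to G\times\Gamma_L\to1 .$$
It contains ${\rm SL}_n(K)$, which has no non-trivial finite quotient. If $\bbV$ is isotrivial on $\cX$, we may take instead $Y=\cX_L$, $L'=L$ and $\Delta=1$. We put
$$N=H^0(Y_\Cp,\bbV\otimes\bbB_e),\qquad W=N\otimes_{B_e}B_\dR .$$
On $Y$ we then have $\RH(\bbV)=W\otimes_R\cO^+$ with the trivial connection.

\begin{Proposition}\label{homogeneous}
There are an algebraic $B_\dR$-linear action $\rho$ of ${\bf G}$ on $W$ and an $R$-lattice $\Lambda\subset W$ with the following properties.

a) $\RH^+(\bbV)=\rho(u(z))(\Lambda\otimes_R\cO^+)$.

b) $\Lambda$ is ${\bf P}$-stable and $t\frn\Lambda\subset\Lambda$.

c) For $\tilde g\in\tilde G$ with image $g\in G$, the operator $\tilde g_*=\rho(g)^{-1}\tilde g$ commutes with $\rho$ and preserves $\Lambda$.
\end{Proposition}

\begin{proof}
The group ${\rm SL}_n(K)$ has no proper open normal subgroup. By Lemma \ref{algebraic} it acts on $W$ through an algebraic representation of $\prod_{K\to\overline K}{\rm SL}_n$. Let $\rho$ be the restriction to the factor of the given embedding. Extend $\rho$ to ${\bf G}$ by letting the center act on each $\mu_n$-isotypic part through the appropriate character $c\mapsto c^a$, $0\leq a<n$. Conjugation by $\tilde g$ and by $g$ agree on ${\rm SL}_n(K)$, and $\Gamma_L$ fixes the given embedding. So $\tilde g_*$ commutes with $\rho$.

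Let $Y_0\subset Y$ be a geometrically connected affinoid open subset. It is stable under a small open subgroup of ${\rm SL}_n(K)$, which acts analytically on $\cO(Y_0)$. Take $\Lambda^0$ as in the proof of Lemma \ref{algebraic}. For large $k$, the module $\RH^+(\bbV)(Y_0)$ contains $t^k\Lambda^0\otimes\cO^+(Y_0)$ and lies in $t^{-k}\Lambda^0\otimes\cO^+(Y_0)$. It is closed there, being cut out by its pairing with the dual lattice. Hence it is stable under the Lie algebra of ${\rm SL}_n(K)$. By $R$-linearity it is stable under the factor of the given embedding. So it is stable under the operators $\rho(\xi)+\xi_Y$ for $\xi\in\mathfrak{sl}_n(K)$, where $\xi_Y$ is the vector field of $\xi$.

In the frame $\rho(u(z))$ the element $x_i$ acts as $-\partial/\partial z_i$. So $\rho(u(z))^{-1}\RH^+(\bbV)(Y_0)$ is stable under all $\partial/\partial z_i$. We claim that if $Q$ is an $R$-module of finite length, then every submodule of $Q\otimes\cO^+(Y_0)$ stable under these derivations is generated by constant vectors. Indeed, if the submodule is non-zero, its $t$-torsion is a non-zero subconnection of the trivial connection $Q[t]\otimes\cO(Y_{0,\Cp})$. It thus contains a non-zero constant vector, and we conclude by induction on the length of $Q$. The claim gives a) on $Y_0$, and such $Y_0$ exhaust $Y$.

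Let $\xi\in{\rm Lie}\,{\bf P}\cap\mathfrak{sl}_n$ and $v\in\Lambda$. Then $\xi$ sends $\rho(u(z))v$ to $\rho(u(z))f(z)$, where $f$ is a polynomial with $f(0)=\rho(\xi)v$. All coefficients of $f$ lie in $\Lambda$, since the monomials are linearly independent modulo $t$. So $\Lambda$ is stable under the connected group ${\bf P}\cap{\rm SL}_n$. This group contains $\mu_n$, hence $\Lambda$ is ${\bf P}$-stable. In our frame the connection is $d+\sum dz_i\otimes x_i$, so (A) gives $t\frn\Lambda\subset\Lambda$.

Thus $\RH^+(\bbV)$ is the homogeneous bundle attached to the ${\bf P}$-module $\Lambda$. An element $\tilde g$ carries it to the bundle attached to $\tilde g_*\Lambda$. Since $\tilde g$ preserves $\RH^+(\bbV)$, this proves c).
\end{proof}

Below we use only a), b) and c), so any $\rho$ with these properties will do. By (A), the fiber of $\bbV\otimes\bbB^+_\dR$ at $y\in Y(L')$ is
\begin{equation}\label{fiber}
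\bbV_y\otimes R=\rho(u(z(y)))\Lambda .
\end{equation}

\section{Some de Rham complexes over $B_\dR^+$}

We first fix some topological facts. Let $\cX_k\subset\cX$ be the affinoid where $|f(q)|\geq|\pi|^k\|q\|$ for all unimodular $K$-linear forms $f$. Let $\cX_k^-$ be the Stein space given by the strict inequalities. Their preimages in $Y$ satisfy $Y_k^-\subset Y_k\subset Y_{k+1}^-$. The space $Y_k^-$ is the complement of a quasi-compact open subset in a smooth dagger affinoid, so its de Rham cohomology is finite-dimensional \cite[Thm.\ A]{GK}. It follows that $H^s_\dR(Y)=\varprojlim_kH^s_\dR(Y_k^-)$, and that the de Rham differentials of $Y_k^-$ and $Y$ have closed image.

For a Fr\'echet space $F$ over $L'$ put $\hat F=F\hot_{L'}R$. This functor is exact, and $\hat F$ is torsion free and $t$-adically complete. For a finitely generated $R$-module $Q$ we put $F\hot Q=\hat F\otimes_RQ$.

Consider the Koszul complex
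$$A^i=\textstyle\bigwedge^i\frn^*\otimes_Kt^{-i}\Lambda,\qquad\partial=\sum_kdz_k\wedge x_k,$$
and the complex $C^\bullet(Y)=\cO(Y)\hot A^\bullet$ with differential $\nabla=d+\partial$. The sheaf $\cO^+$ is acyclic on affinoids and on Stein spaces. So (\ref{poincare}) and Proposition \ref{homogeneous} give
\begin{equation}\label{C}
R\Gamma(Y_\Cp,\bbV\otimes\bbB_\dR^+)=C^\bullet(Y).
\end{equation}
Multiplication by $\rho(u(z))$ identifies $C^\bullet(Y)[1/t]$ with $(\Omega^\bullet(Y)\hot R)\otimes_RW$.

\begin{Lemma}\label{BdR}
We have $H^s(Y_\Cp,\bbV\otimes\bbB_\dR)=\Hom_{L'}(H^s_\dR(Y)',W)$. The natural map from $H^s(C^\bullet(Y))[1/t]=\Hom_{L'}(H^s_\dR(Y)',R)\otimes_RW$ to this space is the inclusion.
\end{Lemma}

\begin{proof}
On the quasi-compact space $Y_k$ the cohomology is computed by $C^\bullet(Y_k)[1/t]$. This projective system is pro-isomorphic to the system $C^\bullet(Y_k^-)[1/t]$, whose cohomology groups are $H^s_\dR(Y^-_k)\otimes_{L'}W$. These are finite-dimensional over $B_\dR$, so $\varprojlim^{(1)}$ vanishes. Now pass to the limit.
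\end{proof}

Next we introduce the weights. For $\lambda=(\lambda_0\leq\cdots\leq\lambda_d)$ let $S_\lambda$ be the irreducible representation of ${\rm GL}(U)$ with extremal weight $\lambda$, so that $S_{(0,\ldots,0,1)}=U$. The irreducible representations of ${\bf M}$ are the $F_\mu=(Ke_0)^{\otimes a}\otimes S_b(U_1)$, where $\mu=(a\,|\,b_1\leq\cdots\leq b_d)$. Let $E_\mu$ be the homogeneous bundle on $\bbP^d_K$ with fiber $F_\mu$.

The center $Z(\frg)$ of the enveloping algebra acts on $E_\mu$ by a character. Under the Harish-Chandra isomorphism this character corresponds to the multiset $\chi(\mu)=\{a,b_1+1,\ldots,b_d+d\}$. We call $\mu$ \emph{singular} if $\chi(\mu)$ has a repetition. In that case $\chi(\mu)$ determines $\mu$. Otherwise $\chi(\mu)=\{\lambda_i+i\}$ for a unique $\lambda$, and $\mu$ is one of the weights
$$\mu_j(\lambda)=(\lambda_j+j\,|\,\lambda_0-1,\ldots,\lambda_{j-1}-1,\lambda_{j+1},\ldots,\lambda_d),\qquad0\leq j\leq d.$$
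Kostant's theorem \cite[Thm.\ 5.14]{Ko} says that $H^j(\frn,S_\lambda)=F_{\mu_j(\lambda)}$, and that this representation occurs only once in $\bigwedge^\bullet\frn^*\otimes S_\lambda$.

Write $A^\bullet=\bigoplus_\mu F_\mu\otimes_KA_\mu^\bullet$ and $W=\bigoplus_\lambda S_\lambda\otimes_KM_\lambda$. Both sums are finite. Each $A_\mu^\bullet$ is a complex of finite free $R$-modules, on which $\tilde G$ acts by the operators $\tilde g_*$. We abbreviate $A_{\lambda,j}=A_{\mu_j(\lambda)}$ and $E^j_\lambda=E_{\mu_j(\lambda)}$. By Kostant's theorem
\begin{equation}\label{kostant}
H^i(A_\mu)[1/t]=M_\lambda\ \mbox{ if }\mu=\mu_i(\lambda),\qquad H^i(A_\mu)[1/t]=0\ \mbox{ otherwise.}
\end{equation}
For $0\leq s\leq d$ we define a lattice in $W$, stable under ${\bf G}$ and $\tilde G$, by
\begin{equation}\label{Lambda_s}
\Lambda_s=t^s\bigoplus\nolimits_\lambda S_\lambda\otimes\im\big(H^s(A_{\lambda,s})\to M_\lambda\big).
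\end{equation}
Equivalently, $H^s(\frn,\Lambda_s)\subset H^s(\frn,W)$ consists of the classes of the $\Lambda$-valued cocycles.

Call a differential operator on $\mathbb A^d$ \emph{invariant} if it commutes with translations and with ${\bf M}$. The invariant operators $E_\mu\to E_{\mu'}$ form the space $\Hom_{\bf M}(\Sym^{a'-a}\frn^*\otimes F_\mu,F_{\mu'})$. Suppose that $\mu$ and $\mu'$ have the same sum of entries. By Pieri's rule this space is one-dimensional if
$$b_1'\leq b_1\leq b_2'\leq\cdots\leq b'_d\leq b_d,$$
and it is zero otherwise. For $\mu=\mu_j(\lambda)$ and $\mu'=\mu_{j'}(\lambda)$ the inequalities hold if $j'\in\{j,j+1\}$. They fail if $j'<j$, since then $a'<a$. They also fail if $j'\geq j+2$, since then $b'_{j+2}=\lambda_{j+1}-1<b_{j+1}$. Let $d_j:E_\lambda^j\to E_\lambda^{j+1}$ be a non-zero invariant operator.

\begin{Lemma}\label{normal_form}
Filter $C^\bullet(Y)=\bigoplus_\mu E_\mu(Y)\hot A^\bullet_\mu$ decreasingly by the first entry $a$ of $\mu$. There is an invertible invariant operator $\Phi$ of degree zero, inducing the identity on the graded pieces, such that
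$$\Phi^{-1}\nabla\Phi=1\otimes\partial+\sum\nolimits_{\lambda,j}d_j\otimes u_{\lambda,j}.$$
Here the $u_{\lambda,j}:A^i_{\lambda,j}\to A^{i+1}_{\lambda,j+1}$ are $R$-linear and anticommute with $\partial$. Moreover, $\Phi$ maps the sum of the terms with $\chi(\mu)=\chi$ onto the generalized $\chi$-eigenspace of $Z(\frg)$.
\end{Lemma}

\begin{proof}
Via $\frn^*=(\frg/{\rm Lie}\,{\bf P})^*$ each $A^i$ is a ${\bf P}$-module, and $C^i(Y)$ is the space of sections of its homogeneous bundle. So $\frg$ acts on $C^\bullet(Y)$, commutes with $\nabla$ and preserves the filtration. The center $Z(\frg)$ acts by invariant operators, and by $\chi(\mu)$ on the $\mu$-part of the graded module. It therefore acts through an artinian quotient, and the projectors $e_\chi$ onto the generalized eigenspaces are invariant operators.

Define $\Phi$ to be $e_{\chi(\mu)}$ on the summand of $\mu$. Then $\Phi-1$ raises the filtration, so $\Phi$ has an invariant inverse. Since $\Phi$ is bijective, the last assertion follows. Hence $\Phi^{-1}\nabla\Phi$ links only weights with the same $\chi$. The operator $d$ raises $a$ by one, while $\partial$ preserves $a$. So the diagonal part is $1\otimes\partial$. The other components are invariant operators with coefficients in $\Hom_R(A_\mu^i,A_{\mu'}^{i+1})$, and Pieri's rule shows that they have the stated form. The anticommutation follows from $\nabla^2=0$.
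\end{proof}

The construction also applies over $K$ to the complex $\Omega^\bullet\otimes S_\lambda$. By Kostant's theorem it splits this complex into an acyclic one and a complex $E^0_\lambda\to\cdots\to E^d_\lambda$. No differential $E_\lambda^j\to E_\lambda^{j+1}$ is zero, for otherwise the constant sections of $E_\lambda^{j+1}$ would give non-zero classes in $H^{j+1}_\dR(\mathbb A^d)\otimes S_\lambda$. We normalize $d_j$ to be this differential. Then $E^\bullet_\lambda$ is the dual BGG complex \cite{Fa,S}. It is ${\bf G}$-equivariant, being the $E_1$-term of the filtered complex $\Omega^\bullet\otimes S_\lambda$. We have
$$H^j(E^\bullet_\lambda(Y))=H^j_\dR(Y)\otimes S_\lambda,$$
and the space of coboundaries $B^j_\lambda(Y)\subset E^j_\lambda(Y)$ is closed.

After inverting $t$, the operators $\Phi$ and $u_{\lambda,j}$ for $W$ are obtained from those for the $S_\kappa$ by tensoring with $M_\kappa$ and summing over $\kappa$. Hence $u_{\lambda,j}$ is $\tilde G$-equivariant and induces the identity of $M_\lambda$ in (\ref{kostant}). In particular it is a quasi-isomorphism after inverting $t$.

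Let $T^s(Y)$ be the $R$-torsion submodule of $H^s(C^\bullet(Y))$.

\begin{Proposition}\label{main_dR}
a) There is a $\tilde G$-equivariant exact sequence
$$0\to T^s(Y)\to H^s(Y_\Cp,\bbV\otimes\bbB^+_\dR)\to\Hom_{L'}(H^s_\dR(Y)',t^{-s}\Lambda_s)\to0,$$
where the second map is induced by $\bbB_\dR^+\subset\bbB_\dR$.

b) $T^s(Y)$ has a finite $\tilde G$-stable filtration whose graded pieces are
\begin{gather*}
E_\mu(Y)\hot H^s(A_\mu)\quad(\mu\mbox{ singular}),\qquad(H^j_\dR(Y)\otimes S_\lambda)\hot H^s(A_{\lambda,j})_{\rm tors},\\
B^j_\lambda(Y)\hot\coker\big(u_{\lambda,j-1}:H^{s-1}(A_{\lambda,j-1})\to H^s(A_{\lambda,j})\big),\\
B^{j+1}_\lambda(Y)\hot\ker\big(u_{\lambda,j}:H^s(A_{\lambda,j})\to H^{s+1}(A_{\lambda,j+1})\big),
\end{gather*}
for all $\lambda$ and $j$. Each right hand factor has finite length over $R$.
\end{Proposition}

\begin{proof}
The group $\tilde G$ commutes with $Z(\frg)$ and preserves the filtration. By Proposition \ref{homogeneous} c) it acts diagonally on the graded pieces $E_\mu(Y)\hot A_\mu$. So we may treat each generalized eigenspace separately. A singular one is the complex $E_\mu(Y)\hot A_\mu^\bullet$. Its cohomology is $E_\mu(Y)\hot H^s(A_\mu)$ by flatness, and this is torsion by (\ref{kostant}).

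Now consider the eigenspace belonging to $\lambda$, and drop $\lambda$ and $Y$ from the notation. Let $\hat B^j\subset\hat Z^j\subset\hat E^j$ be the coboundaries and cocycles of $\hat E^\bullet$, and put $\hat H^j=\hat Z^j/\hat B^j$. All these modules are complete and torsion free, hence completions of free $R$-modules. So there are $R$-linear splittings $\hat E^j\cong\hat B^j\oplus\hat H^j\oplus\hat B^{j+1}$. By Lemma \ref{normal_form}, the eigenspace is then isomorphic as a filtered complex to
\begin{equation}\label{decomposition}
\bigoplus\nolimits_j\hat H^j\otimes_RA_j\ \oplus\ \bigoplus\nolimits_j\hat B^j\otimes_R\big(A_{j-1}\oplus A_j,\ \partial+u_{j-1}\big).
\end{equation}
The cohomology of the second sum is torsion. By (\ref{kostant}), the cohomology in degree $s$ is therefore generated modulo torsion by the classes $x\otimes c$, where $x\in\hat Z^s$ and $c\in A_s^s$ is a cocycle. After inverting $t$, write $c=m+\partial c'$ with $m\in M_\lambda$. Since $d_sx=0$, the element $x\otimes\partial c'$ is a coboundary. So the class of $x\otimes c$ becomes $[x]\otimes m\in\hat H^s\otimes M_\lambda$. Together with (\ref{C}), (\ref{Lambda_s}) and Lemma \ref{BdR} this proves a).

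The splittings need not be equivariant, but the spectral sequence of the filtration by $j$ is. Each summand of (\ref{decomposition}) lies in at most two adjacent steps, so this spectral sequence degenerates at $E_2$. Its $E_2$-term in position $j$ and total degree $s$ is the middle cohomology of
$$\hat E^{j-1}\otimes H^{s-1}(A_{j-1})\xrightarrow{d\otimes u}\hat E^j\otimes H^s(A_j)\xrightarrow{d\otimes u}\hat E^{j+1}\otimes H^{s+1}(A_{j+1}).$$
The chain $\hat B^j\subset\hat Z^j\subset\hat E^j$ induces an equivariant filtration on it with graded pieces
$$\hat B^j\otimes\coker u_{j-1},\qquad\hat H^j\otimes H^s(A_j),\qquad\hat B^{j+1}\otimes\ker u_j .$$
The right hand factors have finite length, except for $H^s(A_s)$. By the proof of a), the step ending with the piece $\hat H^s\otimes H^s(A_s)$ already surjects onto the cohomology modulo torsion. So intersecting the filtration with $T^s$ replaces $H^s(A_s)$ by its torsion submodule and leaves the other pieces unchanged.
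\end{proof}

\begin{Corollary}\label{chain}
We have $\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_d$ and $\Lambda\subset\Lambda_d$.
\end{Corollary}

\begin{proof}
The computation of $H^s(C^\bullet(Y))$ modulo torsion works equally well with the analytic torus $\mathbb G_m^d\subset\mathbb A^d$ in place of $Y$. Put $\omega_s=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_s}{z_s}$. Then $v\in\Lambda_s$ if and only if the class of $\omega_s\otimes v$ is represented by a closed form with values in $\rho(u(z))(\Lambda\otimes\cO^+)$. Multiplying such a form by $dz_{s+1}/z_{s+1}$ gives $\Lambda_s\subset\Lambda_{s+1}$. For $v\in\Lambda$, the form $\omega_d\otimes\rho(u(z))v$ is cohomologous to $\omega_d\otimes v$, so $v\in\Lambda_d$.
\end{proof}

\section{The proof of the main theorem}

We define $\tilde G$-equivariant vector bundles on $\FF$ by $\cE_s=(N,\Lambda_s)$ for $0\leq s\leq d$, and put $\cE_s=\cE_d$ for $s>d$. They form an increasing chain by Corollary \ref{chain}. Terms with a negative cohomological index are zero.

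\begin{Theorem}\label{three}
For $s\geq 0$, the $\tilde G$-module $H^s(Y_\Cp,\bbV)$ has a filtration with graded pieces $H^{s-1,1}(Y,\cE_{s-1})$, $T^s(Y)$ and $H^{s,0}(Y,\cE_s)$. It vanishes for $s>d$.
\end{Theorem}

\begin{proof}
We tensor the fundamental exact sequence (cf.\ \cite{LB,Bo1}) with $\bbV$:
$$0\to\bbV\to(\bbV\otimes\bbB_e)\oplus(\bbV\otimes\bbB^+_\dR)\to\bbV\otimes\bbB_\dR\to0 .$$
Let $\alpha_s$ be the map induced by the second arrow on $H^s(Y_\Cp,-)$. Then $H^s(Y_\Cp,\bbV)$ has the submodule $\coker\alpha_{s-1}$, with quotient $\ker\alpha_s$. By isotriviality we have $H^s(Y_\Cp,\bbV\otimes\bbB_e)=N\otimes H^s(Y_\Cp,\bbB_e)$. By Lemma \ref{BdR} and Proposition \ref{main_dR} a), the restriction of $\alpha_s$ to the second summand has kernel $T^s(Y)$ and cokernel $\Hom(H^s_\dR(Y)',W/t^{-s}\Lambda_s)$. Comparing with (\ref{beta}), we get $\coker\alpha_s=H^{s,1}(Y,\cE_s)$ and an exact sequence
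$$0\to T^s(Y)\to\ker\alpha_s\to H^{s,0}(Y,\cE_s)\to0 .$$
This proves the first assertion.

Since $Y$ is a smooth Stein space, $H^s(Y_\Cp,\Qp)=0$ for $s>d$ \cite{Bo2}. Applying the first assertion to $\Qp$, we find $H^{d,1}(Y,\cO)=0$ and $H^s(Y_\Cp,\bbB_e)=0$ for $s>d$. So only $H^{d,1}(Y,\cE_d)$ could contribute to $H^s(Y_\Cp,\bbV)$ for $s>d$. By (\ref{fiber}) and Corollary \ref{chain}, $\cE_d$ contains the trivial bundle $\bbV_y\otimes\cO$ and agrees with it away from $\infty$. Hence $H^{d,1}(Y,\cE_d)$ is a quotient of $H^{d,1}(Y,\cO)^r=0$.
\end{proof}

We have $H^s(\cX_\Cp,\bbV)=H^s(Y_\Cp,\bbV)^\Delta$, and taking $\Delta$-invariants is exact. So parts i) and ii) of the main theorem follow from Propositions \ref{potential} and \ref{main_dR} b) and Theorem \ref{three}. For iii) let $Y=\cX_L$.

\begin{Proposition}\label{steinberg}
For $i=0,1$, we have $H^{s,i}(\cX_L,\cE)=\Hom_\Qp(v_s,H^i(\FF,\cE))(-s)$.
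\end{Proposition}

\begin{proof}
The computation of Schneider and Stuhler \cite{SS} applies to de Rham cohomology and, by Bosco \cite{Bo1}, to the cohomology of $\bbB_e$ and $\bbB_\dR$. It identifies $H^s(\cX)$ with the space of homomorphisms from the integral form of $v_s$ to $H^{2s}(\bbP^d)$, naturally in the cohomology theory. The $s$-th power of the hyperplane class generates $H^{2s}(\bbP^d_\Cp,\bbB_e(s))$, and it corresponds to its de Rham analogue under $\Qp(1)=\Qp t$. Thus
$$H^s(\cX_\Cp,\bbB_e)=\Hom_\Qp(v_s,t^{-s}B_e)\subset\Hom_\Qp(v_s,B_\dR)=\Hom_K(H^s_\dR(\cX)',B_\dR).$$
So for $\cE=(N,\Lambda')$ the map (\ref{beta}) arises from $N\to W/\Lambda'$ by applying the exact functor $\Hom_\Qp(v_s,-)(-s)$.
\end{proof}

The spaces $F$ in Proposition \ref{main_dR} b) are now defined over $K$, and we may form $F\hot Q$ over $K$. The space $H^k_\dR(\cX)\otimes S_\lambda$ is $v_k'\otimes S_\lambda$. The other two types are described by the results of \cite{O1,O2}. For a homogeneous bundle $\cF$ put
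$$\tilde H_j(\cF)=\ker\big(H^{d-j}_{\bbP^j_K}(\bbP^d_K,\cF)\to H^{d-j}(\bbP^d_K,\cF)\big),$$
where we use algebraic local cohomology. Let $St_{d-j}$ be the Steinberg representation of ${\rm GL}_{d-j}(K)$.

\begin{Proposition}\label{OS}
Let $F=E_\mu(\cX)$ with $\mu$ singular, or $F=B^k_\lambda(\cX)$ with $1\leq k\leq d$. Put
$$M_j=\tilde H_j(E_\mu),\quad\mbox{respectively}\quad M_j=\im\big(\tilde H_j(E^{k-1}_\lambda)\to\tilde H_j(E^k_\lambda)\big).$$
Then $F$ has a filtration $F=Z^0\supset\cdots\supset Z^d=0$ by closed $G$-stable subspaces with $(Z^j/Z^{j+1})'\cong\cF^G_{P_{(j+1,d-j)}}(M_j,St_{d-j})$.
\end{Proposition}

\begin{proof}
Write $\Psi_j(M)=\cF^G_{P_{(j+1,d-j)}}(M,St_{d-j})'$. This is an exact covariant functor \cite{OS}. By \cite[Thm.\ 1]{O1}, in the form given in \cite[\S2]{O2}, the space $\cF(\cX)$ has a filtration by closed subspaces whose last step is $H^0(\bbP^d_K,\cF)$, together with exact sequences
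$$0\to\Psi_j(\tilde H_j(\cF))\to{\rm gr}^j\cF(\cX)\to v_{d-j}'\otimes H^{d-j}(\bbP^d_K,\cF)\to0,\qquad0\leq j<d .$$
For singular $\mu$, Bott's theorem gives $H^*(\bbP^d_K,E_\mu)=0$. This settles the first case.

By \cite[Thm.\ 1$'$]{O2} and its proof, these filtrations make $E^\bullet_\lambda(\cX)$ a filtered complex whose spectral sequence degenerates at $E_1$, and the complexes $\tilde H_j(E^\bullet_\lambda)$ are acyclic. Give $B^k_\lambda(\cX)$ the induced filtration. Then $Z^d=0$, because $H^0(\bbP^d_K,E_\lambda^k)=0$ for $k\geq1$. By the degeneration, $Z^j/Z^{j+1}$ is the space of coboundaries of ${\rm gr}^jE^\bullet_\lambda(\cX)$ in degree $k$. The subcomplex $\Psi_j(\tilde H_j(E^\bullet_\lambda))$ is acyclic, and by Bott's theorem the quotient is concentrated in degree $d-j$. So the complex and this subcomplex have the same coboundaries, namely $\Psi_j(M_j)$.
\end{proof}

This completes the proof of the main theorem.

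\section{Some examples}

We begin with the automorphic local systems, over $L=\breve K$. Let $E$ be a finite extension of $\Qp$ which contains all conjugates of $K$ and splits each algebra $D\otimes_{K,\sigma}E$. An embedding $\sigma$ gives a map $p_\sigma:\FF\otimes E\to\FF\otimes K$ of degree $[E:K]$. The divisors $\infty_\sigma=p_\sigma^*\infty$ are disjoint, and their sum is the preimage of $\infty\in\FF$.

An idempotent of rank one in $D\otimes_{K,\sigma}E$ cuts out of $\bbV_D\otimes_{K,\sigma}E$ an $E$-local system $\bbV_\sigma$ of rank $n$. It also cuts out of $p_\sigma^*\cO(-1/n)$ a line bundle $\cL_\sigma$ of degree $-[E:K]/n$. By (\ref{VD}) we have $\bbV_\sigma\otimes_E\cO=p_\sigma^*\cU\otimes\cL_\sigma$. We put
$$\bbV_\lambda=\bigotimes\nolimits_\sigma S_{\lambda^\sigma}(\bbV_\sigma),\qquad\cL=\bigotimes\nolimits_\sigma\cL_\sigma^{|\lambda^\sigma|},\qquad\cL_s=\cL\Big(\sum\nolimits_\sigma\lambda^\sigma_s\infty_\sigma\Big).$$
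The degree of $\cL_s$ is the one given in the introduction.

\begin{proof}[Proof of the Corollary]
Away from the $\infty_\sigma$, the bundle $\bbV_\lambda\otimes_E\cO$ is the constant bundle $W_\lambda\otimes_E\cL$. So $\bbV_\lambda$ is isotrivial. The bundle $\cL$ comes from an isocrystal over $\overline{\mathbb F}_p$ of rank one with coefficients in $E$. Its completion above $\infty$ is therefore $E\otimes_\Qp R$, compatibly with $\Gamma_{\breve K}$. Hence
$$W=\bigoplus\nolimits_\sigma S_{\lambda^\sigma}\otimes_KB_\dR\otimes_{K,\sigma}W^\sigma,$$
and we take for $\rho$ the action on the first factors. Let $S_{\lambda^\sigma,i}$ be the part of weight $i$ for ${\rm GL}(Ke_0)$. By (\ref{fiber}) and the definition of $\cU$,
$$\Lambda=\bigoplus\nolimits_{\sigma,i}S_{\lambda^\sigma,i}\otimes_Kt^{-i}R\otimes_{K,\sigma}W^\sigma .$$
Consider the summand of one $\sigma$. Since $\frn^*$ has weight one, we get for $\mu=(a\,|\,b)$
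$$A_\mu^\bullet=\Hom_{\bf M}\big(F_\mu,\textstyle\bigwedge^\bullet\frn^*\otimes S_{\lambda^\sigma}\big)\otimes_Kt^{-a}R\otimes_{K,\sigma}W^\sigma .$$
By Kostant's theorem the only non-zero cohomology groups are $H^s(A_{\lambda^\sigma,s})=t^{-\lambda^\sigma_s-s}R\otimes W^\sigma$, and the maps $u$ are the inclusions. So $\cE_s$ is the direct image of $W_\lambda\otimes_E\cL_s$. In Proposition \ref{main_dR} b) only the cokernel term with $j=s$ survives. Part iii) of the main theorem now gives the assertion.
\end{proof}

The theorem has content beyond this case. Let $K=L=\Qp$, $d=1$ and $k\geq3$. Locally choose a basis $f_0,f_1$ of $U\otimes\bbB_\dR^+$ such that $f_0$ lifts a generator of $\ell$. Let $\mathcal G$ be the modification of $\Sym^kU\otimes\cO$ whose lattice at $\infty$ has the basis
$$t^{-1}f_0^k,\qquad f_0^if_1^{k-i}\quad(0<i<k),\qquad tf_1^k .$$
It has degree zero. It is independent of the choices and $G$-equivariant, since
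$$\mathcal G=(\Sym^k\cU)((1-k)\infty)+\big((\Sym^kU\otimes\cO)\cap(\Sym^k\cU)(-\infty)\big).$$

\begin{Proposition}
We have $\mathcal G=\bbV\otimes\cO$ for an isotrivial $G$-equivariant local system $\bbV$ of rank $k+1$ on $\cX$. Its bundles are $\cE_0=\Sym^kU\otimes\cO(-\infty)$ and $\cE_1=\Sym^kU\otimes\cO(\infty)$. The module $T^1(\cX)$ is a successive extension of
$$B^1_{(0,k)}(\cX)\hot(t^{-2}R/tR)\qquad\mbox{and}\qquad E_{(i|k-i)}(\cX)\hot\Cp(-1),\quad2\leq i\leq k-1 .$$
The local system $\bbV\otimes E$ is not a direct sum of local systems $S_\kappa\otimes\bbV_\lambda$.
\end{Proposition}

\begin{proof}
By \cite{KL}, bundles which are pointwise semistable of degree zero come from local systems. So we check semistability at a geometric point. Let $S\subset\Sym^kU$ be the smallest rational subspace whose base change contains $\ell^k$, and put $m=\dim S$. Replacing $tf_1^k$ by $f_1^k$ enlarges $\mathcal G$ to $\mathcal S\oplus\cO^{k+1-m}$, where $\mathcal S\cong\cO(1/m)$ is the modification of $S\otimes\cO$ along $\ell^k$.

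A semistable subbundle of $\mathcal G$ of positive degree would lie in $\mathcal S$. It would equal $\mathcal S$, since proper subsheaves of $\cO(1/m)$ have degree at most zero. Then $S\otimes\cO\subset\mathcal G$, so every binary form in $S$ is divisible by $\ell$. The greatest common divisor of these forms is rational and divides $\ell^k$. So $\ell$ would be rational, which is impossible on $\cX$. This gives $\bbV$.

By (\ref{fiber}), $\Lambda$ has the basis $t^{-1}e_0^k$, $e_0^ie_1^{k-i}$, $te_1^k$. The differential $\partial:\Lambda\to t^{-1}\Lambda\,dz$ lowers the exponent of $e_0$ by one. For $\mu=(i\,|\,k-i)$ it is bijective on $A_\mu$ if $i\in\{1,k\}$, and injective with cokernel $\Cp(-1)$ if $2\leq i\leq k-1$. The two remaining weights belong to $\lambda=(0,k)$. They give $H^0(A_{\lambda,0})=tR$ and $H^1(A_{\lambda,1})=t^{-2}R$. The descriptions of $\cE_s$ and $T^1$ now follow from (\ref{Lambda_s}) and the spectral sequence in the proof of Proposition \ref{main_dR}.

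Suppose finally that $\bbV\otimes E$ is a sum of local systems $S_\kappa\otimes\bbV_\lambda$. Since $W$ is $\Sym^k$-isotypic, one of $S_\kappa$ and $S_\lambda$ is one-dimensional in each summand. The elementary divisors of $\Lambda_0\subset\Lambda_1$ are then $1$ or $t^k$. But here they all equal $t^2$.
\end{proof}

\begin{thebibliography}{ALBM}

\bibitem[ALBM]{ALBM} J. Ansch\"utz, A.-C. Le Bras, L. Mann, {\it A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve}, preprint arXiv:2412.20968.
\bibitem[Bo1]{Bo1} G. Bosco, {\it On the $p$-adic pro-\'etale cohomology of Drinfeld symmetric spaces}, preprint arXiv:2110.10683.
\bibitem[Bo2]{Bo2} G. Bosco, {\it Rational $p$-adic Hodge theory for rigid-analytic varieties}, preprint arXiv:2306.06100.
\bibitem[Bou]{Bou} N. Bourbaki, {\it Groupes et alg\`ebres de Lie}, Chapitres 2 et 3, Hermann (1972).
\bibitem[BQ]{BQ} C. Breuil, Z. Qian, {\it Splitting and making explicit the de Rham complex of the Drinfeld space}, preprint arXiv:2407.06651.
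\bibitem[CS]{CS} A. \v{C}ap, V. Sou\v{c}ek, {\it Curved Casimir operators and the BGG machinery}, SIGMA {\bf 3}, 111 (2007).
\bibitem[CDN]{CDN} P. Colmez, G. Dospinescu, W. Nizio{\l}, {\it Cohomology of $p$-adic Stein spaces}, Invent. Math. {\bf 219}, 873--985 (2020).
\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, {\it Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. {\bf 36}, 483--562 (2023).
\bibitem[Fa]{Fa} G. Faltings, {\it On the cohomology of locally symmetric Hermitian spaces}, Lecture Notes in Math. {\bf 1029}, 55--98 (1983).
\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, {\it Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque {\bf 406} (2018).
\bibitem[GK]{GK} E. Gro\ss e-Kl\"onne, {\it Finiteness of de Rham cohomology in rigid analysis}, Duke Math. J. {\bf 113}, 57--91 (2002).
\bibitem[KL]{KL} K. Kedlaya, R. Liu, {\it Relative $p$-adic Hodge theory: foundations}, Ast\'erisque {\bf 371} (2015).
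\bibitem[Koh]{Koh} J. Kohlhaase, {\it Lubin--Tate and Drinfeld bundles}, Tohoku Math. J. {\bf 63}, 217--254 (2011).
\bibitem[Ko]{Ko} B. Kostant, {\it Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. {\bf 74}, 329--387 (1961).
\bibitem[LB]{LB} A.-C. Le Bras, {\it Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine}, Duke Math. J. {\bf 167}, 3455--3532 (2018).
\bibitem[LNRZ]{LNRZ} S. Li, W. Nizio{\l}, E. Reinecke, B. Zavyalov, {\it Poincar\'e duality for pro-\'etale $\mathbf Q_p$-local systems}, preprint arXiv:2609.12110.
\bibitem[LZ]{LZ} R. Liu, X. Zhu, {\it Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. {\bf 207}, 291--343 (2017).
\bibitem[O1]{O1} S. Orlik, {\it Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. {\bf 172}, 585--656 (2008).
\bibitem[O2]{O2} S. Orlik, {\it The de Rham cohomology of Drinfeld's half space}, M\"unster J. Math. {\bf 8}, 169--179 (2015); arXiv:1304.3132.
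\bibitem[O3]{O3} S. Orlik, {\it The pro-\'etale cohomology of Drinfeld's upper half space}, Doc. Math. {\bf 26} (2021).
\bibitem[OS]{OS} S. Orlik, M. Strauch, {\it On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. {\bf 28}, 99--157 (2015).
\bibitem[S]{S} P. Schneider, {\it The cohomology of local systems on $p$-adically uniformized varieties}, Math. Ann. {\bf 293}, 623--650 (1992).
\bibitem[SS]{SS} P. Schneider, U. Stuhler, {\it The cohomology of $p$-adic symmetric spaces}, Invent. Math. {\bf 105}, 47--122 (1991).
\bibitem[SW1]{SW1} P. Scholze, J. Weinstein, {\it Moduli of $p$-divisible groups}, Camb. J. Math. {\bf 1}, 145--237 (2013).
\bibitem[SW2]{SW2} P. Scholze, J. Weinstein, {\it Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies {\bf 207} (2020).
\bibitem[V]{V} A. Vanhaecke, {\it Cohomologie de syst\`emes locaux $p$-adiques sur les rev\^etements du demi-plan de Drinfeld}, preprint arXiv:2405.10048.

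\end{thebibliography}
\end{document}
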